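\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\overline{\mathcal{C}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sub}[1]{\bigskip\noindent{\it #1}\par\nopagebreak\noindent}

\newtheorem*{MainA}{Theorem A}
\newtheorem*{MainB}{Theorem B}
\newtheorem*{MainC}{Theorem C}
\newtheorem*{Cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Free Subgroups of Groups of Birational Transformations in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
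Let $K$ be a field of any characteristic. We prove that a group of birational transformations of a $K$-variety, of any dimension, either contains a nonabelian free group or has a finite subnormal series whose factors are abelian or locally finite. In particular, the subgroups of the Cremona groups and of the groups $\Aut\,\A^n_K$ contain no counterexample to the problems of von Neumann and Day, and none of them has intermediate growth.

The proof uses neither resolution of singularities nor minimal models. It combines a ping-pong argument based on the Hodge index theorem with a determinant method.
\end{abstract}

{\it Summary}

Introduction

1. Main Definitions and Conventions

2. Lorentzian Cones

3. A Ping-Pong Argument

4. Polynomial Degree Growth

5. Orbits Lie on Hypersurfaces of Small Degree

6. An Invariant Subfield of $K(X^m)$

7. Proof of the Alternative

\section*{Introduction}

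Let $K$ be a field. For a variety $X$ over $K$, let $\Bir\,X$ be its group of birational transformations. The Cremona group $\Cr_n(K)=\Bir\,\P^n_K$ contains the group $\Aut\,\A^n_K$ of polynomial automorphisms.

\sub{0.1 General Introduction}
These groups are often compared with linear groups. Mathieu \cite{M} has shown how limited the direct comparison is. The group $\Aut\,\A^2_K$ has large linear subgroups, but in dimension three even the natural subgroups of finite codimension are nonlinear, for every field $K$. Hence the theorems on linear groups cannot be imported through representations. The first one to test is the alternative of Tits \cite{T}: a linear group without nonabelian free subgroups is solvable-by-(locally finite).

\smallskip
\centerline{\it Question: which subgroups of $\Bir\,X$ have no nonabelian free subgroup?}
\smallskip

In dimension two, the answer is due to Lamy \cite{La}, Cantat \cite{Ca} and Urech \cite{U} over $\mathbb C$, and to Lamy and Urech in positive characteristic, see \cite{Lo}. Lamy and Przytycki \cite{LP} treated the tame automorphisms of $\A^3$ in characteristic zero. For the regular automorphisms of a projective variety, which act linearly on the N\'eron--Severi group, see \cite{Z}\cite{Hu1}.

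Our aim is the case of positive characteristic and arbitrary dimension. There one has no resolution of singularities, no minimal model program, and no $p$-adic flows as in \cite{CX}. The method found to replace them works over every field.

Call a group {\it quasi-solvable} if it has a finite subnormal series in which each factor is abelian or locally finite.

\begin{MainA}
Let $E/K$ be a finitely generated field extension, of any characteristic. Every subgroup of $\Aut(E/K)$ either contains a nonabelian free group or is quasi-solvable.

In particular, this holds for the subgroups of $\Cr_n(K)$ and of $\Aut\,\A^n_K$, for all $n$ and all $K$.
\end{MainA}

Quasi-solvable groups are elementary amenable. Chou's theorems \cite{Ch} on that class give at once the following

\begin{Cor}
Let $G$ be a subgroup of $\Aut(E/K)$.

(i) If $G$ has no nonabelian free subgroup, then $G$ is amenable. If $G$ is amenable, then it is elementary amenable.

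(ii) If $G$ is finitely generated, then it is virtually nilpotent or it has exponential growth. If moreover it is a torsion group, then it is finite.
\end{Cor}

For example, neither Thompson's group $F$ nor the Grigorchuk group embeds in a Cremona group, over any field.

The locally finite factors cannot be removed from Theorem A, as $\mathrm{PGL}(2,\overline{\mathbb F}_p)$ shows. For a finitely generated (f.g.\ in the sequel) linear group, Tits also proves virtual solvability. {\it We do not prove this stronger conclusion for f.g.\ groups of birational maps in characteristic $p$.} What is missing is a control of the locally finite groups of birational maps. The results of \cite{PS} provide one in characteristic zero, and we know no substitute in characteristic $p$.

Theorem A is deduced from two statements. In both, $K$ is algebraically closed and $X$ is a projective variety of dimension $n\geq1$. A f.g.\ subgroup of $\Bir\,X$ has {\it polynomial degree growth of exponent $a$} if its elements of word length at most $R$ have degree $O(R^a)$.

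\begin{MainB}
Let $G\subset\Bir\,X$ be a group without nonabelian free subgroups. Then $G$ has a subgroup $G_0$ of finite index such that every f.g.\ subgroup of the derived group $(G_0,G_0)$ has polynomial degree growth, with an exponent depending only on $n$.
\end{MainB}

\begin{MainC}
Let $N\subset\Bir\,X$ be a group whose f.g.\ subgroups all have polynomial degree growth of exponent $a$. Let $N$ act diagonally on $X^m$, for a suitable integer $m$ depending only on $n$.

Then there is an $N$-stable field $F$, with $K\subsetneq F\subset K(X^m)$, on which $N$ acts through a group whose f.g.\ subgroups are virtually nilpotent of bounded Hirsch length.
\end{MainC}

For $N=\mathrm{PGL}(2,K)$, one can think of the field generated by the cross-ratio. If $N$ acts on the fibres of a fibration, one can think of the functions on the base.

\sub{0.2 About the main points of the paper}
Sections 2 to 4 prove Theorem B. They only use that intersection numbers of nef divisors satisfy the Hodge inequality. So they are written for an abstract {\it Lorentzian cone}, a notion modelled on the Lorentzian polynomials of \cite{BH}. The faces of a limit cone play the role of linear subspaces. If no proper face has a finite orbit, we play ping-pong with the contractions of minimal rank. Otherwise we split the problem into two smaller ones, as for block triangular matrices.

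The outline is that of Tits. The measure argument of Lemma \ref{position} goes back to Furstenberg \cite{F}, and the use of $ghg^{-1}$ in Lemma \ref{pingpong} is borrowed from \cite{BG}. Lemma \ref{dominate} is a known reverse Khovanskii--Teissier inequality, see \cite{Da}\cite{HX}. For the use of such inequalities to estimate degrees, and for the degree growth of a single map, see \cite{Da}\cite{X}\cite{Hu2}.

Sections 5 and 6 prove Theorem C, which is the main new point. A diagonal transformation of $X^m$ preserves the partial diagonals. This forces a certain interpolation determinant to vanish to a high order along each of them. When the degrees grow polynomially and $m$ is large, the order is too high and the determinant is zero. Hence the orbit of a generic point of $X^m$ under a ball of radius $R$ lies on a hypersurface of degree $R^{O(1)}$.

Such determinants come from Diophantine geometry \cite{BP}, and the comparison of vanishing orders with volumes is in the spirit of \cite{MR}. A chain construction, similar to Campana's quotients \cite{Cam}, turns the hypersurface into an invariant subfield. Gromov's theorem on polynomial growth then applies.

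In Section 7 we show that a group with a nonconstant invariant on $X^m$ either embeds in an algebraic group or preserves a fibration. Theorem A follows by induction on the dimension.

\section{Main Definitions and Conventions}

\noindent{\it 1.1 Group theoretical notations}

\noindent From now on, a {\it free subgroup} is a nonabelian one. For a f.g.\ group with a fixed finite symmetric generating set, $\ell(g)$ is the word length and $B_R$ is the ball of radius $R$.

An extension of two quasi-solvable groups is quasi-solvable. So is a group with a quasi-solvable subgroup of finite index. We will use four known results.

\smallskip
(T) {\it A subgroup of an algebraic group is quasi-solvable if it has no free subgroup.} This is \cite{T} for linear groups. The general case follows from Chevalley's structure theorem.

(ST) {\it For each $d$ there are $R_0$ and $h$ with the following property. If $\mathrm{Card}\,B_R\leq R^d$ for one $R\geq R_0$, then the group is virtually nilpotent of Hirsch length at most $h$.} This is the form of Gromov's theorem proved in \cite{ST}.

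(HL) {\it A group whose f.g.\ subgroups are virtually nilpotent of bounded Hirsch length is (locally finite)-by-(virtually solvable).} This is a special case of \cite{HL}.

(W) {\it Let a group be the quotient of a constructible set over an algebraically closed field by a constructible equivalence relation, with a constructible group law. Then it is isomorphic to an algebraic group.} This is due to Weil, van den Dries and Hrushovski, see \cite{vdD}\cite{Po}.

\sub{1.2 Divisors and degrees}
Except in 7.2, the field $K$ is algebraically closed. After a birational change, $X\subset\P^M$ is normal and projectively normal, of dimension $n\geq1$. Let $H$ be a hyperplane section, and let $A_\delta$ be the space of forms of degree $\delta$ on $X$. We view forms as polynomials on a fixed affine chart.

By a {\it divisor} we mean a real Cartier divisor on some normal projective model of $X$, identified with its pullbacks to higher models. The group $\Bir\,X$ acts on divisors and preserves intersection numbers. We set $\deg g=g^*H\cdot H^{n-1}$.

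Two inequalities hold in every characteristic, see \cite{Laz}, 1.6 and 2.2, and \cite{Da}. For nef divisors, the {\it Hodge inequality} is
\begin{equation}\label{hodge}
(x\,y\,z)^2\geq(x\,x\,z)(y\,y\,z),
\end{equation}
where $z$ is a product of $n-2$ nef divisors. {\it Siu's inequality} states that if $A$ is nef and big and $B$ is nef, then $tA-B$ is big for $t>n\,BA^{n-1}/A^n$.

\begin{lemma}\label{forms}
Any $g\in\Bir\,X$ is given by forms of degree $\deg g$.
\end{lemma}

\begin{proof}
Let $D$ be a member of the linear system $g^*|H|$ on $X$. It is a Weil divisor of degree $\deg g$. A prime divisor of degree $d$ lies in a hypersurface of degree $d$ not containing $X$. Hence some nonzero form of degree $\deg g$ vanishes on $D$. Multiply by this form the rational functions defining $g$, whose poles are bounded by $D$, and use projective normality.
\end{proof}

\noindent{\it 1.3 Generic points}

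\noindent Let $\Omega$ be an algebraically closed extension of $K$ of large infinite transcendence degree. A point of $X^m(\Omega)$ is {\it generic} if it lies on no proper subvariety defined over $K$. Any two generic points are conjugate under $\Aut(\Omega/K)$. Every element of $\Bir\,X$ is a local isomorphism at each generic point, and maps it to a generic point.

\section{Lorentzian Cones}

\noindent{\it 2.1 Two inequalities}

\noindent A {\it Lorentzian cone of degree $n\geq1$} is a nonempty convex cone $\cC$ in a real vector space, with a symmetric $n$-linear form on its span. The form is written as a product. It is required to be positive on $\cC^n$ and to satisfy \eqref{hodge} on $\cC$. A {\it similitude} is a linear automorphism of $\cC$ which multiplies the form by a constant.

The nef and big divisors of 1.2 form a Lorentzian cone, on which $\Bir\,X$ acts.

\begin{lemma}\label{ptolemy}
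Let $Q$ be a symmetric bilinear form on the span of a convex cone. Assume that $Q(x,y)\geq0$ and $Q(x,y)^2\geq Q(x,x)Q(y,y)$ on the cone. Let $b$ be an element of the cone with $Q(b,\cdot)\neq0$.

(i) The form $Q$ is negative semidefinite on $b^\perp$.

(ii) For $x,y,z$ in the cone and not in $b^\perp$, we have
\[
\sqrt{Q(x,z)Q(y,b)}\leq\sqrt{Q(x,y)Q(z,b)}+\sqrt{Q(y,z)Q(x,b)} .
\]
In particular, if $Q(b,b)>0$ then $Q(x,z)Q(b,b)\leq4\,Q(x,b)Q(z,b)$.
\end{lemma}

\begin{proof}
Let $v=x-x'$ be in $b^\perp$, with $x,x'$ in the cone. Choose $y$ in the cone with $Q(b,y)>0$, and set $b'=b+\epsilon(x+x'+y)$. The hypothesis applies to $b'$ and $b'+tv$ for small $t$, and it gives $Q(b',v)^2\geq Q(b',b')Q(v,v)$. The left side is $O(\epsilon^2)$, while $Q(b',b')\geq2\epsilon Q(b,y)$. Hence $Q(v,v)\leq0$.

For (ii), rescale so that $Q(x,b)=Q(y,b)=Q(z,b)=1$. Let $|\cdot|$ be the seminorm $\sqrt{-Q}$ on $b^\perp$. Then
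\[
2Q(x,y)=|x-y|^2+Q(x,x)+Q(y,y),
\]
and similarly for the other pairs. Thus $\sqrt{2Q(x,y)}$ and $\sqrt{2Q(y,z)}$ are at least the lengths of the vectors $(|x-y|,\sqrt{Q(x,x)},0)$ and $(|y-z|,0,\sqrt{Q(z,z)})$. The sum of these vectors has length at least $\sqrt{2Q(x,z)}$.
\end{proof}

For $x,y\in\cC$, write $x\leq y$ if $xz\leq yz$ for every product $z$ of $n-1$ elements of $\cC$. Set $c=4^{n-1}$.

\begin{lemma}\label{dominate}
For $x,B\in\cC$, we have $x\leq c\,\dfrac{xB^{n-1}}{B^n}\,B$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_{n-1}\in\cC$, and set
\[
r_i=\frac{x\,z_1\cdots z_i\,B^{n-1-i}}{z_1\cdots z_i\,B^{n-i}} .
\]
The last assertion of Lemma \ref{ptolemy}, for $Q(v,w)=vw\,z_1\cdots z_iB^{n-2-i}$, gives $r_{i+1}\leq4r_i$.
\end{proof}

Fix $H\in\cC$, scale the form so that $H^n=1$, and set $\|x\|=xH^{n-1}$. Thus $x\leq c\|x\|H$. The {\it degree} of a similitude $g$ is $\|gH\|$. By Lemma \ref{dominate}, another choice of $H$ changes the degrees by a bounded factor.

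\sub{2.2 The limit cone}
Fix a nonprincipal ultrafilter on the positive integers. Limits in $j$ and the words {\it almost all $j$} refer to it.

Let $\bC$ be the cone of all sequences $x=(x_j)$ in $\cC$ such that $\|x_j\|$ is bounded. It contains $\cC$ as the constant sequences. Products are defined by taking limits, which are finite by Lemma \ref{dominate}. They are nonnegative on $\bC$ and satisfy \eqref{hodge}. Similitudes act on $\bC$ termwise.

Write $x\preceq y$ if, for every $\epsilon>0$, we have $x_j\leq y_j+\epsilon H$ for almost all $j$. This relation is transitive and invariant under similitudes. It implies $xz\leq yz$ for all products $z$ of $n-1$ elements of $\bC$.

The {\it rank} of $x\in\bC$ is the largest $r$ with $x^rH^{n-r}>0$. By Lemma \ref{dominate}, any product containing $r+1$ factors equal to $x$ vanishes. Hence the rank is invariant under similitudes.

\begin{lemma}\label{span}
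Assume that $u$ and $x+u$ have the same rank $r\geq1$. Then
\[
x\preceq c\,\frac{x\,u^{r-1}H^{n-r}}{u^rH^{n-r}}\,u .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{dominate} to $x_j$ and $u_j+\epsilon H$. We have $xu^iH^{n-1-i}=0$ for $i\geq r$. Therefore, when $\epsilon\to0$, the ratio $x(u+\epsilon H)^{n-1}/(u+\epsilon H)^n$ tends to $r/n$ times the displayed fraction.
\end{proof}

A {\it face} is a nonempty convex subcone $F$ of $\bC$ such that $x\preceq y$ and $y\in F$ imply $x\in F$. Its {\it rank} is the largest rank of its elements. If $u\in F$ has this rank, Lemma \ref{span} shows that
\[
F=\{x\mid x\preceq\lambda u\ \text{for some }\lambda>0\}.
\]
Hence two nested faces of the same rank are equal, and $\bC$ is the only face of rank $n$. The intersection of two faces is a face.

\sub{2.3 The two cones attached to a face}
Let $F$ be a face of rank $r$, with $0<r<n$. Let $\cC_1$ be the set of elements of rank $r$ in $F$, and let $\cC_2$ be the set of elements of rank $n$ in $\bC$. Fix $u\in\cC_1$. We endow $\cC_1$ and $\cC_2$ with the forms
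\[
x_1\cdots x_r\,H^{n-r}\quad\text{and}\quad u^r\,y_1\cdots y_{n-r}.
\]
They are positive by Lemma \ref{span}. So $\cC_1$ and $\cC_2$ are Lorentzian cones, of degrees $r$ and $n-r$.

\begin{lemma}\label{factor}
Let $x$ be a product of $r$ elements of $\cC_1$ and let $y$ be a product of $n-r$ elements of $\cC_2$. Then
\[
(xy)(u^rH^{n-r})=(xH^{n-r})(u^ry).
\]
Consequently, a similitude of $\cC$ preserving $F$ acts by similitudes on $\cC_1$ and $\cC_2$.
\end{lemma}

\begin{proof}
Write $x=x_1\cdots x_r$ and $y=y_1\cdots y_{n-r}$. Let $x'$ be obtained by replacing $x_1$ with $x_1'\in\cC_1$. Set
\[
Q(v,w)=vw\,x_2\cdots x_r\,y_2\cdots y_{n-r}.
\]
Then $Q(y_1,y_1)>0$, and $Q$ vanishes on the span of $x_1$ and $x_1'$. Choose $\lambda$ such that $v=x_1-\lambda x_1'$ is orthogonal to $y_1$. As $v$ is isotropic, Lemma \ref{ptolemy}(i) shows that it lies in the kernel of $Q$.

Thus the ratio $xy/x'y$ does not depend on $y_1$. By symmetry, it does not depend on $y$. The formula follows by replacing the factors of $x$ with $u$, one at a time.
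\end{proof}

\section{A Ping-Pong Argument}

In this section, $G$ is a group acting linearly on a Lorentzian cone $\cC$ of degree $n$ and preserving the form. We assume that the action is {\it irreducible}. This means that no face of rank $r$, with $0<r<n$, has a finite orbit.

\sub{3.1 General position}
The next lemma replaces the use of the Zariski topology in the linear case.

\begin{lemma}\label{position}
Let finitely many elements $x_i\in\bC$ of positive rank and finitely many faces $F_k\neq\bC$ be given. There is $h\in G$ such that $hx_i\notin F_k$ and $h^{-1}x_i\notin F_k$ for all $i$ and $k$.
\end{lemma}

\begin{proof}
Let $x$ be one of the $x_i$. For a countable subgroup $\Gamma$, let $F(\Gamma)$ be the smallest face which contains $x$ and has a finite $\Gamma$-orbit. It increases with $\Gamma$. If its rank is maximal, it has a finite orbit under every countable subgroup, hence under $G$, so it equals $\bC$. Fix a countable $\Gamma$ such that $F(\Gamma)=\bC$ for all the $x_i$.

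Let $\mu$ be a symmetric probability measure with support $\Gamma$. For $T\subset\Gamma$, set
\[
\mathfrak m(T)=\lim_j\frac1j\sum_{k=1}^j\mu^{*k}(T).
\]
This is a finitely additive probability, invariant under inversion. For a face $F$, set $f(F)=\mathfrak m\{h\mid hx\in F\}$. Then
\[
f(F)=\sum_{g\in\Gamma}\mu(g)f(g^{-1}F).
\]

Let $r$ be the least rank of a face on which $f$ is positive. Two distinct faces of rank $r$ meet in a face of smaller rank. Hence the values of $f$ on the faces of rank $r$ have sum at most $1$, and their maximum is reached on a finite nonempty set. By the displayed equation, this set is $\Gamma$-stable. One of its members contains $x$, so $r=n$.

Therefore the finitely many sets $\{h\mid h^{\pm1}x_i\in F_k\}$ have measure zero, and they do not cover $\Gamma$.
\end{proof}

\noindent{\it 3.2 Contractions of minimal rank}

\begin{lemma}\label{pingpong}
If the degrees of the elements of $G$ are unbounded, then $G$ has a free subgroup.
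\end{lemma}

\begin{proof}
To a sequence $g=(g_j)$ in $G$, attach
\[
u(g)=\Big(\frac{g_jH}{\|g_jH\|}\Big)\in\bC,\qquad
\Ker(g)=\Big\{x\in\bC\ \Big|\ \lim_j\frac{\|g_jx_j\|}{\|g_jH\|}=0\Big\}.
\]
The set $\Ker(g)$ is a face which does not contain $H$. The {\it rank} of $g$ is the rank of $u(g)$. It is positive, and it is less than $n$ exactly when $\|g_jH\|$ tends to infinity.

Let $r<n$ be the least rank of a sequence. By minimality, there is $c_0>0$ such that $u(g)^rH^{n-r}\geq c_0$ for all sequences $g$. Set $\kappa=c^{r+1}/c_0$.

\smallskip\noindent
{\it Step 1: rigidity of the image.} Let $g$ have rank $r$. Let $w$ be a sequence with $u(w)\notin\Ker(g)$. Equivalently, there is $b>0$ with
\[
\|g_jw_jH\|\geq b\,\|g_jH\|\,\|w_jH\|\quad\text{for almost all }j.
\]
Since $w_jH\leq c\|w_jH\|H$, we get $u(gw)\preceq(c/b)\,u(g)$. By minimality of $r$, both $u(gw)$ and $u(g)+u(gw)$ have rank $r$. Lemma \ref{span} now gives
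\begin{equation}\label{rigid}
u(g)\preceq\kappa\,u(gw).
\end{equation}
The point is that $\kappa$ does not depend on $b$.

\smallskip\noindent
{\it Step 2: the players.} Elements of $G$ are viewed as constant sequences. For $h\in G$, the elements $u(gh)$ and $u(g)$ lie in the same faces, and so do $u(hg)$ and $hu(g)$. Moreover $\Ker(gh)=h^{-1}\Ker(g)$ and $\Ker(hg)=\Ker(g)$.

Let $g$ have rank $r$. By Lemma \ref{position}, choose $h$ with $h^{\pm1}u(g^{-1})\notin\Ker(g)$. By Step 1, both $\gamma=ghg^{-1}$ and $\gamma^{-1}$ have rank $r$.

Next choose $h_1$ with $h_1^{\pm1}u(\gamma^{\pm1})\notin\Ker(\gamma^{\pm1})$ for all choices of signs, and set $\alpha=\gamma h_1$. Finally choose $h_2$ with $h_2^{\pm1}u(\alpha^{\pm1})\notin\Ker(\alpha^{\pm1})$ for all choices of signs, and set $\alpha'=h_2\alpha h_2^{-1}$.

The four {\it letters} $\alpha^{\pm1},\alpha'^{\pm1}$ have rank $r$. For two letters $p,q$ with $q\neq p^{-1}$, we have $u(p)\notin\Ker(q)$. So there is $\beta>0$ such that, for all these pairs,
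\[
\|q_jp_jH\|\geq\beta\,\|q_jH\|\,\|p_jH\|\quad\text{for almost all }j.
\]

\smallskip\noindent
{\it Step 3: the game.} Set $b=\min(1,\beta/2\kappa)$. We claim that for almost all $j$, for every $w\in G$ and all letters with $q\neq p^{-1}$,
\[
\|p_jwH\|\geq b\,\|p_jH\|\,\|wH\|\ \Longrightarrow\ \|q_jp_jwH\|\geq b\,\|q_jH\|\,\|p_jwH\| .
\]
Otherwise, for some pair $p,q$, there is a sequence $w$ of counterexamples. By \eqref{rigid}, for each $\epsilon>0$ and almost all $j$,
\[
\frac{p_jH}{\|p_jH\|}\leq\kappa\,\frac{p_jw_jH}{\|p_jw_jH\|}+\epsilon H .
\]
Apply $q_j$, take norms, and divide by $\|q_jH\|$. This gives $\beta\leq\kappa b+\epsilon$, which is false for small $\epsilon$.

Choose $j$ such that the claim holds and $b\|p_jH\|>1$ for all four letters. Starting from $w=1$, an induction shows that $\|wH\|>1$ for every nonempty reduced word $w$ in $\alpha_j$ and $\alpha_j'$. Hence these two elements freely generate a free group.
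\end{proof}

\section{Polynomial Degree Growth}

\noindent{\it 4.1 A triangular estimate}

\noindent Let $F$, $r$, $u$, $\cC_1$ and $\cC_2$ be as in 2.3.

\begin{lemma}\label{triangular}
Let $\Gamma$ be a f.g.\ group of similitudes of $\cC$ which preserves $F$ and the forms of $\cC$, $\cC_1$ and $\cC_2$. Assume that the degrees on $B_R$ are $O(R^{a_1})$ in $\cC_1$ and $O(R^{a_2})$ in $\cC_2$. Then they are $O(R^{2+ra_1+a_2})$ in $\cC$.
\end{lemma}

\begin{proof}
Consider the $\Gamma$-invariant function
\[
\Phi(x,\theta,y)=\Big(\frac{x\,\theta^{r-1}y^{n-r}}{\theta^r\,y^{n-r}}\Big)^{1/2},\qquad x,y\in\cC_2,\ \theta\in\cC_1 .
\]
Let $g\in B_R$, and set $x=gH$ and $\theta=gu$. By Lemma \ref{span}, $\|\theta\|=O(R^{a_1})$. By Lemma \ref{factor}, $\theta^rz=u^rz$ for every product $z$ of $n-r$ elements of $\cC_2$.

Let $s$ be a generator and set $H'=s^{-1}H$. Then $\Phi(sx,s\theta,H)=\Phi(x,\theta,H')$. For $0\leq i<n-r$, apply Lemma \ref{ptolemy}(ii) to the form
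\[
Q(v,w)=vw\,\theta^{r-1}H'^{\,i}H^{n-r-1-i},
\]
with $b=\theta$. We get
\[
\sqrt{\frac{Q(x,H')}{Q(H',\theta)}}\leq\sqrt{\frac{Q(x,H)}{Q(H,\theta)}}+\sqrt{\frac{Q(H,H')\,Q(x,\theta)}{Q(H,\theta)\,Q(H',\theta)}} .
\]
The denominators do not depend on $g$. By Lemma \ref{dominate}, we have $Q(H,H')=O(\|\theta\|^{r-1})$ and $Q(x,\theta)=O(xu^rH^{n-r-1})=O(R^{a_2})$. Summing over $i$, the inequalities telescope to
\[
\Phi(sx,s\theta,H)\leq\Phi(x,\theta,H)+O\big(R^{((r-1)a_1+a_2)/2}\big).
\]
Adding these estimates along a word for $g$, we obtain
\[
\Phi(x,\theta,H)^2=O(R^{2+(r-1)a_1+a_2}).
\]

It remains to compare this quantity with $\|x\|$. For $0\leq i\leq r-1$, set
\[
\rho_i=\frac{x\,\theta^iH^{n-1-i}}{\theta^{i+1}H^{n-1-i}} .
\]
For $i\leq r-2$, the last assertion of Lemma \ref{ptolemy}, with $Q(v,w)=vw\,\theta^iH^{n-2-i}$ and $b=\theta$, gives $\rho_i\leq4\rho_{i+1}$. Since $\rho_0=\|x\|/\|\theta\|$ and $\rho_{r-1}=\Phi(x,\theta,H)^2$, the lemma follows.
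\end{proof}

\noindent{\it 4.2 Proof of Theorem B}

\noindent We prove the statement for any group $G$ without free subgroups acting by similitudes on a Lorentzian cone of degree $n$, by induction on $n$. After multiplying the action by a positive character, we can assume that $G$ preserves the form. This does not change the action of $(G,G)$.

If the action is irreducible, the degrees are bounded by Lemma \ref{pingpong}, and we take $G_0=G$. This covers the case $n=1$.

Otherwise, a subgroup $G_1$ of finite index preserves a face of rank $r$, with $0<r<n$. By Lemma \ref{factor}, it acts by similitudes on $\cC_1$ and $\cC_2$. The induction hypothesis provides two subgroups of finite index in $G_1$. Let $G_0$ be their intersection. Its derived group preserves the three forms, so Lemma \ref{triangular} applies to each of its f.g.\ subgroups.\qed

\section{Orbits Lie on Hypersurfaces of Small Degree}

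In Sections 5 and 6, $\Gamma\subset\Bir\,X$ is a f.g.\ group with polynomial degree growth of exponent $a$, and $R$ is a large integer. A quantity is {\it polynomially bounded} if it is at most $R^b$ for all large $R$, where $b$ depends only on $X$ and $a$. How large $R$ has to be may depend on $\Gamma$.

\sub{5.1 An almost invariant linear system}
Set $c_1=2n(n^n+1)$.

\begin{lemma}\label{system}
There is a space $V_1\subset A_e$ of forms, with $e$ polynomially bounded, such that

(i) $V_1$ defines a birational map from $X$ onto its image, and

(ii) its moving part $L$ is such that $c_1L-\gamma^*L$ is big for all $\gamma\in B_R$.
\end{lemma}

\begin{proof}
Set $w(g)=2^{-\lceil\ell(g)/R\rceil}$. Choose $g_1,\dots,g_n\in\Gamma$ maximizing
\[
\mu=w(g_1)\cdots w(g_n)\ \big(g_1^*H\cdots g_n^*H\big).
\]
By Lemma \ref{dominate}, the intersection number is $O(\prod\deg g_i)$. Hence the maximum exists. Let $2^{-l}$ be the smallest of the $w(g_i)$. Since $\mu\geq H^n$, we have $2^l=O((1+lR)^{na})$. So $2^l$ and the $\deg g_i$ are polynomially bounded.

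Set $A=\sum w(g_i)\,g_i^*H$. Then $A^n\geq\mu$. For any $g\in\Gamma$, expanding $A^{n-1}$ gives $w(g)\,g^*H\cdot A^{n-1}\leq n^{n-1}\mu$. By Siu's inequality, $(n^n+1)A-w(g)\,g^*H$ is big. For $\gamma\in B_R$ we have $w(g_i)\leq2w(g_i\gamma)$. Therefore $c_1A-\gamma^*A$ is big.

Let $V_1$ be the product over $i$ of $2^lw(g_i)$ copies of the space of forms defining $g_i$ in Lemma \ref{forms}. Its moving part is $L=2^lA$.
\end{proof}

The degree $d=L^n$ of the image of $X$ is at most $e^nH^n$, so it is polynomially bounded.

\sub{5.2 Sections with a high order of vanishing}
Let $x\in X(\Omega)$ be generic. Let $\omega$ be the supremum of $\mathrm{ord}_x(s)/k$, over all $k\geq1$ and all nonzero $s\in H^0(kL)\otimes\Omega$. It does not depend on $x$, and $\omega\geq1$. Set $\tau=1/(n4^{n+1})$.

\begin{lemma}\label{orders}
There are polynomially bounded integers $q$ and $\delta_0$ with the following property. Let $V\subset A_{qe}$ be spanned by the products of $q$ elements of $V_1$. Then $A_{\delta_0}\otimes V$ contains at least $\frac12\dim V$ elements $\sigma$, linearly independent over $K(X)$, such that $\sigma(x,\cdot)$ vanishes at $x$ to order at least $\tau q\omega$ for each generic $x$.
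\end{lemma}

\begin{proof}
Take $q=\max(2d,n/\tau)$. The image of $X$ projects birationally onto a hypersurface of degree $d$ in $\P^{n+1}$. Hence
\[
\dim V\geq\frac{d\,(q-d)^n}{n!}\geq\frac{d\,(q/2)^n}{n!} .
\]

Choose local parameters at $x$. For a nonzero section $s$, let $v(s)\in\mathbb N^n$ be the least exponent of its Taylor series in the graded lexicographic order. The sum $|v(s)|$ of its coordinates is $\mathrm{ord}_x(s)$. Let $\Delta$ be the Okounkov body of $L$, that is, the closure of the set of all $v(s)/k$. It is a convex body of volume $d/n!$, see \cite{KK}\cite{LM}. It contains the standard simplex, because $V_1$ separates tangent vectors at $x$. The maximum of $|\cdot|$ on $\Delta$ is $\omega$.

Let $0<\epsilon<1$. The homothety of ratio $1-\epsilon$, centred at a point of $\Delta$ where this maximum is reached, maps $\Delta$ into $\{|v|\geq\epsilon\omega\}$. Therefore the part of $\Delta$ where $|v|<\epsilon\omega$ has volume at most $n\epsilon d/n!$.

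Consider the subspace of $V\otimes\Omega$ where the order at $x$ is at least $\tau q\omega$. Its codimension is the number of values $v(s)$ on $V\otimes\Omega$ with $|v(s)|<\tau q\omega$. The unit cubes based at these values lie in $(q+n)\Delta$, in the region $|v|<\tau q\omega+n$. Since $\tau q\omega+n\leq2\tau(q+n)\omega$, the codimension is at most
\[
(2q)^n\cdot\frac{2n\tau d}{n!}\leq\frac12\dim V .
\]

It remains to choose a basis of this subspace of controlled degree in $x$. Set $t=\lceil\tau q\omega\rceil$. By B\'ezout's theorem, $t\leq qeH^n$. Let $f_1,\dots,f_p$ generate the ideal of $X$ in the affine chart, with coordinates $z\in\A^M$. A polynomial $s(z)$ vanishes on $X$ to order at least $t$ at $x$ exactly when
\[
s-\sum h_if_i\in(z-x)^t
\]
for some polynomials $h_i$ of degree less than $t$ in $z-x$. Expanding in powers of $z-x$ gives a linear system with at most $t^M$ equations. Its coefficients are polynomials in $x$ of degree $qe+O(1)$. By Cramer's rule, its solutions are spanned by vectors whose entries are polynomials in $x$ of polynomially bounded degree.
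\end{proof}

\noindent{\it 5.3 Vanishing at many generic points}

\begin{lemma}\label{grid}
Let $D$ be an integral divisor and $\lambda$ an integer such that $\lambda L-D$ is big. Let $(x_1,\dots,x_{j^n})$ be a generic point of $X^{j^n}$. If a nonzero element of $H^0(D)\otimes\Omega$ has order at least $t$ at each $x_i$, then $jt\leq\lambda\omega$.
\end{lemma}

\begin{proof}
Some multiple $k(\lambda L-D)$ has a nonzero section. Multiplying it by the $k$-th power of the given section, we get a section of $k\lambda L$ with order at least $kt$ at each $x_i$.

The existence of such a section is a rank condition on a matrix of jets. Since it holds at the generic tuple, it holds for every tuple of points in a fixed dense open subset of $X$, over any extension field.

Choose \'etale coordinates $z$ at a generic point $x$, and a subset $T\subset K$ with $j$ elements. We use the $\Omega((\epsilon))$-points $z=\epsilon y$, for $y\in T^n$. We obtain a section $s$ with coefficients in $\Omega[[\epsilon]]$, nonzero modulo $\epsilon$. Its reduction has order at most $k\lambda\omega$ at $x$.

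Substitute $z=\epsilon y$ in the Taylor series of $s$, where $y$ is now a variable. The first nonzero coefficient of the resulting series in $\epsilon$ is a polynomial $f(y)$ of degree at most $k\lambda\omega$. It has multiplicity at least $kt$ at each point of $T^n$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, the sum of the multiplicities of $f$ on $T^n$ is at most $j^{n-1}\deg f$. Hence $jkt\leq k\lambda\omega$.
\end{proof}

\noindent{\it 5.4 The determinant}

\noindent Fix an integer $j>4c_1/\tau$ and set $m=j^n+1$. This number depends only on $n$. Embed $X^m$ by the Segre embedding, fix a generic point $\bx=(x_1,\dots,x_m)$ of $X^m$, and set $\cK=K(\bx)\simeq K(X^m)$.

\begin{lemma}\label{hypersurface}
There is a nonzero form $P$ on $X^m$, with coefficients in $\cK$ and of polynomially bounded degree, such that $P(\gamma\bx)=0$ for all $\gamma\in B_R$.
\end{lemma}

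\begin{proof}
Keep the notation of Lemma \ref{orders}, and set $t=\tau q\omega$. Choose a polynomially bounded $\delta\geq qe$ such that $\dim A_{\delta-\delta_0}\geq\frac12\dim A_\delta$. Set
\[
\cV=A_\delta^{\otimes(m-1)}\otimes V,\qquad\rho=\dim\cV .
\]
We view $\cV$ as a space of functions on $X^m$, with a basis $S_1,\dots,S_\rho$. For $\gamma_1,\dots,\gamma_\rho\in B_R$, consider
\[
\mathcal D(y)=\det\big(S_k(\gamma_lx_1,\dots,\gamma_lx_{m-1},\gamma_ly)\big)_{k,l} .
\]
Up to a factor which is invertible at the generic points, $\mathcal D$ is a section of the divisor $D=\sum_l\gamma_l^*(qL)$. By Lemma \ref{system}, $c_1\rho qL-D$ is big.

Fix $i<m$. Take the elements $\sigma$ of Lemma \ref{orders} in the $i$-th and $m$-th variables. Multiply them by $A_{\delta-\delta_0}$ in the $i$-th variable and by $A_\delta$ in each remaining variable. As the $\sigma$ are independent over $K(X)$, these products span a subspace $\cV_i\subset\cV$ of dimension at least $\rho/4$.

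Each $\gamma_l$ is a local isomorphism at $x_i$, and $\gamma_lx_i$ is generic. So for $S\in\cV_i$, the function $y\mapsto S(\gamma_lx_1,\dots,\gamma_lx_{m-1},\gamma_ly)$ has order at least $t$ at $y=x_i$. A change of basis of $\cV$ multiplies $\mathcal D$ by a nonzero constant. Using a basis adapted to $\cV_i$, we get
\[
\mathrm{ord}_{x_i}\mathcal D\geq\rho t/4\qquad\text{for all }i<m.
\]

If $\mathcal D$ were nonzero, Lemma \ref{grid} would give $j\rho\tau q\omega/4\leq c_1\rho q\omega$, contrary to the choice of $j$. Hence $\mathcal D(x_m)=0$, for every choice of the $\gamma_l$. So the evaluations at the points $\gamma\bx$, for $\gamma\in B_R$, do not span the dual of $\cV\otimes\cK$. Take a nonzero $P$ in their common kernel.
\end{proof}

\section{An Invariant Subfield of $K(X^m)$}

Set $\nu=nm=\dim X^m$ and $R'=\nu(R+\nu)$. Let $P$ be the form given by Lemma \ref{hypersurface} for the radius $R'$. By Lemma \ref{forms}, there is a polynomially bounded $\delta$ with the following property. For each $\gamma\in B_{R'}$, some form of degree $\delta$ vanishes at a generic point $\by$ exactly when $P(\gamma\by)=0$. We denote this form by $P\circ\gamma$.

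\sub{6.1 A covering of the orbit}
Let $\overline\cK\subset\Omega$ be the algebraic closure of $\cK$.

\begin{lemma}\label{cover}
The set $B_R\bx$ is covered by a family $\mathcal W$ of irreducible subvarieties of $X^m$, defined over $\overline\cK$, such that

(i) the cardinality of $\mathcal W$ is polynomially bounded, and

(ii) for $W\in\mathcal W$, any form of degree $\delta$ which vanishes on $W\cap B_R\bx$ vanishes on $W$.
\end{lemma}

\begin{proof}
Start with the family $\{X^m\}$. If a member $W$ violates (ii), it does so for a form defined over $\overline\cK$. Replace $W$ by those components of its intersection with this form which meet $B_R\bx$. The process terminates. By B\'ezout's theorem, it does not increase $\sum_W\deg(W)\,\delta^{\dim W}$. Hence $\mathrm{Card}\,\mathcal W\leq\deg(X^m)\,\delta^\nu$.
\end{proof}

Each $W\in\mathcal W$ contains a generic point of $X^m$. So every $f\in K(X^m)$ restricts to a rational function on $W$. For $i\geq0$, set
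\[
F_i=\{f\in K(X^m)\mid f\circ s\text{ is constant on }W,\text{ for all }s\in B_i,\ W\in\mathcal W\}.
\]
The $F_i$ form a decreasing sequence of subfields containing $K$. They are algebraically closed in $K(X^m)$, since each $W$ is irreducible.

\sub{6.2 Chains}
Call a pair $(\by,\by')$ of generic points a {\it step} if $s^{-1}\by'\in\sigma(W)$ for some $s\in B_\nu$, some $W\in\mathcal W$, and some $\sigma\in\Aut(\Omega/K)$ with $\sigma(\bx)=\by$. The set of steps is stable under $\Aut(\Omega/K)$.

\begin{lemma}\label{chain}
If $\bz$ is reached from $\bx$ by at most $\nu$ steps, then $P(\bz)=0$.
\end{lemma}

\begin{proof}
Let $\bx=\by_0,\by_1,\dots$ be the chain. We show by induction that $P(\gamma\by_i)=0$ for all $\gamma\in B_{R'-i(R+\nu)}$. For $i=0$, this is the definition of $P$.

Let $s$, $W$ and $\sigma$ define the step $(\by_{i-1},\by_i)$, and let $\gamma\in B_{R'-i(R+\nu)}$. By induction, $P\circ(\gamma s)$ vanishes on $B_R\by_{i-1}=\sigma(B_R\bx)$. By Lemma \ref{cover}(ii), transported by $\sigma$, it vanishes on $\sigma(W)$. In particular it vanishes at $s^{-1}\by_i$.
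\end{proof}

\begin{lemma}\label{nonconstant}
We have $F_\nu\neq K$.
\end{lemma}

\begin{proof}
Let $e_l$ be the largest transcendence degree of $K(\by,\bz)$ over $K(\by)$, among the pairs of generic points joined by $l$ steps. We have $e_0=0$, and $e_l<\nu$ for $l\leq\nu$ by Lemma \ref{chain}. So $e_{l+1}\leq e_l$ for some $l<\nu$.

Take a pair $(\by,\bz)$ realizing $e_l$. Let $Z(\by)$ be the smallest closed subset of $X^m$ which is defined over $K(\by)$ and contains $\bz$. It has pure dimension $e_l$. By conjugation, $Z(\by)$ is defined for every generic $\by$.

The set $Z(\by)$ is a proper subset containing a generic point, so it is not defined over $K$. Its smallest field of definition lies in the perfect closure of $K(\by)$. Hence there is a nonconstant $f\in K(X^m)$ such that $f(\by)$ belongs to this field, for every generic $\by$. We claim that $f\in F_\nu$.

Let $s\in B_\nu$ and $W\in\mathcal W$. Let $\by'$ be a point of $W$ which is generic on $W$ over $\overline\cK$, and set $\by=s\by'$. Then $(\bx,\by)$ is a step.

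Let $Z'$ be an irreducible component of $Z(\by)$, and let $\bz$ be generic on $Z'$ over the algebraic closure of $\cK(\by)$. The pair $(\by,\bz)$ is conjugate to the chosen one. So $\bz$ is reached from $\bx$ by $l+1$ steps, and its locus over $\overline\cK$ has dimension at most $e_{l+1}\leq e_l$. This locus is irreducible and contains $Z'$, so it equals $Z'$.

Thus every component of $Z(\by)$ is defined over $\overline\cK$. Therefore $f(s\by')=f(\by)$ lies in $\overline\cK$. This means that $f\circ s$ is constant on $W$.
\end{proof}

\noindent{\it 6.3 Proof of Theorem C}

\smallskip\noindent
{\it Step 1: a f.g.\ group $\Gamma$.} By Lemma \ref{nonconstant}, the fields $F_0\supset\dots\supset F_\nu$ have transcendence degrees between $1$ and $\nu$. They are algebraically closed in $K(X^m)$, so $F_i=F_{i+1}$ for some $i<\nu$. If $f\in F_{i+1}$ and $s$ is a generator, then $f\circ s\in F_i$. Hence $F_i$ is $\Gamma$-stable.

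Let $g,g'\in B_R$ be such that $g\bx$ and $g'\bx$ lie on the same $W\in\mathcal W$. Then $f(g\bx)=f(g'\bx)$ for all $f\in F_i$, so $g$ and $g'$ induce the same automorphism of $F_i$.

Thus, in the image of $\Gamma$ in $\Aut\,F_i$, the ball of radius $R$ has at most $\mathrm{Card}\,\mathcal W\leq R^b$ elements. Here $b$ depends only on $X$ and $a$. Take $R$ large enough to apply (ST). The image is then virtually nilpotent, of Hirsch length at most some $h$ which depends only on $X$ and $a$.

\smallskip\noindent
{\it Step 2: the group $N$.} Let $\Gamma\subset N$ be f.g. Consider all $\Gamma$-stable subfields of $K(X^m)$, containing $K$, on which $\Gamma$ acts through a virtually nilpotent group of Hirsch length at most $h$. Let $F_\Gamma$ be the algebraic closure in $K(X^m)$ of their compositum. By Step 1, $F_\Gamma\neq K$.

The field $F_\Gamma$ is finite over the compositum of at most $\nu$ of these subfields. A f.g.\ finite-by-(virtually nilpotent) group is virtually nilpotent. So $\Gamma$ acts on $F_\Gamma$ through a virtually nilpotent group of Hirsch length at most $\nu h$.

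If $\Gamma\subset\Gamma'$, then $F_{\Gamma'}\subset F_\Gamma$. Choose $\Gamma$ such that $F=F_\Gamma$ has the least transcendence degree. Then $F=F_{\Gamma'}$ for every f.g.\ $\Gamma'\subset N$ containing $\Gamma$. This field has the required properties.\qed

\section{Proof of the Alternative}

\noindent{\it 7.1 Groups with an invariant on $X^m$}

\begin{lemma}\label{invariant}
Let $N_1\subset\Bir\,X$ be a group which fixes a nonconstant element of $K(X^m)$. Then one of the following holds.

(i) $N_1$ preserves a field $E'$, with $\Omega\subset E'\subset\Omega(X)$, whose transcendence degree over $\Omega$ is neither $0$ nor $n$.

(ii) $N_1$ embeds in an algebraic group.
\end{lemma}

\begin{proof}
Let $I_k$ be the field of invariants of $N_1$ in $K(X^k\times X)$. For a generic point $\ba\in X^k(\Omega)$, let $E(\ba)$ be the algebraic closure in $\Omega(X)$ of the field generated over $\Omega$ by the functions $f(\ba,\cdot)$, for $f\in I_k$. Its transcendence degree $t_k$ does not depend on $\ba$.

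After permuting the factors, the given invariant depends on the last variable. So $t_{m-1}>0$. Choose $k$ such that $t_k$ is maximal.

\smallskip\noindent
{\it Case $t_k<n$.} If $(\ba,\mathbf b)$ is generic in $X^{2k}$, then $E(\ba,\mathbf b)$ contains $E(\ba)$ and $E(\mathbf b)$. By maximality, the three fields are equal. Any two generic points of $X^k$ are both independent of some third one. Hence $E'=E(\ba)$ does not depend on $\ba$.

For $g\in N_1$ and $f\in I_k$, we have $f(g\ba,\cdot)\circ g=f(\ba,\cdot)$. So $g^*E(g\ba)=E(\ba)$, and (i) holds.

\smallskip\noindent
{\it Case $t_k=n$.} Choose $f_1,\dots,f_n\in I_k$ such that the map
\[
\phi_\ba=(f_i(\ba,\cdot))_i:X_\Omega\dashrightarrow\P^n_\Omega
\]
is generically finite. Let $\mathbf G\supset N_1$ be the group of all $g\in\Bir\,X$ fixing $f_1,\dots,f_n$.

The pullback $D_\ba$ of a hyperplane by $\phi_\ba$ is nef and big. So $\lambda D_\ba-H$ is big for some $\lambda$. By conjugation, the same $\lambda$ works for all generic $\ba$. For $g\in\mathbf G$ we have $\phi_{g\ba}\circ g=\phi_\ba$. Hence $\lambda D_\ba-g^*H$ is big, and
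\[
\deg g\leq\lambda\,D_\ba H^{n-1}.
\]

By Lemma \ref{forms}, all elements of $\mathbf G$ are given by forms of one fixed degree. The tuples of such forms which define an element of $\mathbf G$ make up a constructible set. Equality and composition of the corresponding maps are constructible relations. By (W), $\mathbf G$ is isomorphic to an algebraic group.
\end{proof}

\noindent{\it 7.2 Proof of Theorem A}

\noindent We argue by induction on the transcendence degree $n$ of $E/K$, for all fields $K$ at once. For $n=0$, the group $\Aut(E/K)$ is finite. Assume that $n\geq1$, and let $G\subset\Aut(E/K)$ have no free subgroup. Then no subquotient of $G$ has one.

The algebraic closure of $K$ in $E$ is finite over $K$. Passing to a subgroup of finite index, we can assume that $K$ is algebraically closed in $E$. Then $E\otimes_K\overline K$ has a unique minimal prime, and $G$ acts faithfully on its residue field. So we can assume that $K$ is algebraically closed and that $G\subset\Bir\,X$, with $X$ as in 1.2.

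Let $G_0$ be the subgroup given by Theorem B, and set $N=(G_0,G_0)$. Theorem C applies to $N$ and provides a field $F\neq K$. Let $N_1$ be the kernel of the action of $N$ on $F$. By (HL), the group $N/N_1$ is quasi-solvable.

Now apply Lemma \ref{invariant} to $N_1$. In case (ii), $N_1$ is quasi-solvable by (T). In case (i), $N_1$ is an extension of a subgroup of $\Aut(E'/\Omega)$ by a subgroup of $\Aut(\Omega(X)/E')$. Both field extensions are finitely generated, of transcendence degree less than $n$. So $N_1$ is quasi-solvable by induction.

Therefore $N$ is quasi-solvable. Since $G_0/N$ is abelian and $G_0$ has finite index, $G$ is quasi-solvable.\qed

\end{document}
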